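# Weak Fano threefolds of degree twelve and stable curves of genus seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth weak Fano 3-folds $V$ with $(-K_V)^3=12$ whose anti-canonical model is terminal and has Picard number one. No restriction is put on the Picard number of $V$, which takes every value from 1 to 12. The deformation types are indexed by acyclic orientations of explicitly described graphs of genus 7. The proof attaches to each anti-canonical model a curve of arithmetic genus 7 which determines it and has corresponding singularities.

## 1. Introduction

A smooth surface with nef and big anti-canonical divisor resolves a del Pezzo surface with Du Val points, and its $K$-trivial curves are recorded by a Dynkin diagram. One would like a comparable description of *weak Fano 3-folds*, the smooth complex projective 3-folds $V$ with $-K_V$ nef and big.

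Most of what is known concerns Picard number two. Takeuchi [T] lists those with a del Pezzo fibration of degree $\ne6$ and finitely many $K$-trivial curves. Degree 6 and the other extremal rays are studied in [Fk], [JPR] and [CM]. For arbitrary Picard number there are classifications when $-K_V$ is divisible (see [KP1]) and when $V$ is toric (see [CHNP]). In index one, Kuznetsov and Prokhorov [KP2] describe the anti-canonical models with a single node, and Fujita [Fj] studies examples of Picard number three. To our knowledge, for no family of prime Fano 3-folds has the full list of weak Fano 3-folds resolving its terminal degenerations been known. We give this list in genus 7. Three notions are needed to explain it.

The first is primeness. By a *prime Fano 3-fold of genus 7* we mean a Fano 3-fold $X$ with terminal Gorenstein singularities, $\rho(X)=1$ and $(-K_X)^3=12$. It need not be factorial. Its smooth projective small resolutions are called *prime weak Fano 3-folds of genus 7*. These are the weak Fano 3-folds of degree 12 which have finitely many $K$-trivial curves and an anti-canonical model of Picard number one.

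The second is Mukai's duality. A smooth $X$ is a linear section of the spinor tenfold, and the orthogonal linear section is a smooth non-tetragonal curve of genus 7 ([M], [IM], [Ku]). The description as a linear section is extended to factorial $X$ in [KP2] and [BKM]. Swinarski [Sw] found some singular curve sections by computer. We use the duality for all singular sections. We also set up a second duality, for the degenerations of Takeuchi's quartic del Pezzo fibration [T, (2.11.5)].

The third is the dual graph of a stable curve. Its edges will be the flopping curves of $V$, and a flop will reverse edges.

The aim of this article is to classify prime weak Fano 3-folds of genus 7 up to deformation. Other genera are not treated.

The theorems are stated in Section 2, and the two dualities are established in Section 3. Section 4 shows that they account for every $X$. Sections 5 and 6 determine the graphs occurring in the two cases, and Section 7 passes from $X$ to $V$.

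## 2. Results

**(2.1)** A *graph* is finite and connected, may have multiple edges, and has a weight $g_v\ge0$ at each vertex. Its *genus* is $b_1+\sum g_v$. A *cut* is a division of the vertices into two non-empty sides, and its *size* is the number of edges between them. A side has *positive genus* if it contains a cycle or a vertex of positive weight.

Let $\Gamma$ be a graph of genus 7 without loops, all of whose cuts have size at least 3.

We say that $\Gamma$ is *of type S* if every cut with both sides of positive genus has size at least 5.

Let $d_v\ge0$ be integers attached to the vertices, with $\sum d_v=4$. We say that $(\Gamma,d)$ is *of type T* if the following hold.

- (T1) Every cut with $\sum d_v=2$ on each side has size at least 5.
- (T2) If $d_v\le1$, then $g_v=0$. The vertices with $d_v=0$ span a forest, and each tree of this forest is joined to each other vertex $w$ by at most $d_w$ edges.

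Deformations below are through smooth weak Fano 3-folds. As in [T], $e$ denotes the number of $K$-trivial curves on a general member.

**(2.2) Theorem.** *The deformation types of prime weak Fano 3-folds of genus 7 correspond one to one to the isomorphism classes of the following data.*

| Data | $\rho(V)$ | $e$ | $h^{1,2}(V)$ |
|---|---|---|---|
| $\Gamma$ of type S, an acyclic orientation | #vertices | #edges | $\sum g_v$ |
| $(\Gamma,d)$ of type T, an acyclic orientation, a sign $\pm$ | #vertices + 1 | #edges + 1 | $\sum g_v$ |

*On a general member the $K$-trivial curves are disjoint $(-1,-1)$-curves. Flopping it changes the orientation and the sign, and all choices of these are reached by flops.*

**(2.3) Supplement.**

(2.3.1) There are 16 types with $\rho=2$. Fourteen come from the graphs of type S with two vertices:

| $(g_1,g_2)$ | (0,5) | (0,4) | (0,3) | (1,2) | (0,2) | (1,1) | (0,1) | (0,0) |
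|---|---|---|---|---|---|---|---|---|
| $e$ | 3 | 4 | 5 | 5 | 6 | 6 | 7 | 8 |
| number of types | 2 | 2 | 2 | 2 | 2 | 1 | 2 | 1 |

The other two come from the one-vertex graph of type T. They are [T, (2.11.5)] and its flop. The first column is [T, (2.13.6)] and its flop.

(2.3.2) The Picard number takes exactly the values $1,\dots,12$. There are more than 1800 types with $\rho=12$.

**(2.4)** The graphs are dual graphs of curves $C$ obtained as follows.

**(S)** Let $\Sigma^\pm\subset\mathbb P(\mathbb S^\pm)=\mathbb P^{15}$ be the spinor tenfolds in the mutually dual half-spin representations of $\mathrm{Spin}(10)$. For a 7-dimensional subspace $W\subset\mathbb S^-$, put
$$C=\Sigma^-\cap\mathbb P(W),\qquad \tilde X=X=\Sigma^+\cap\mathbb P(W^\perp).$$

**(T)** Let $l_1,l_2$ be independent linear forms and $q_{ij}$ quadratic forms in $y=(y_1,\dots,y_4)$. Put
$$\Psi=\sum_{i=1}^2u_i\bigl(x\,l_i(y)+t_0q_{i0}(y)+t_1q_{i1}(y)\bigr).$$
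Let $\mathbb P[0,1^4]=\mathbb P(\mathcal O\oplus\mathcal O(1)^4)\to\mathbb P^1$ have tautological class $H$ and fiber $F$. Its coordinates $x,y_i,t_j$ have classes $H,H-F,F$. With subscripts denoting partial derivatives, put
$$C=\{\Psi_x=\Psi_{t_0}=\Psi_{t_1}=0\}\subset\mathbb P^3_y\times\mathbb P^1_u,\qquad \tilde X=\{\Psi_{u_1}=\Psi_{u_2}=0\}\subset\mathbb P[0,1^4].$$
Let $f:C\to\mathbb P^1_u$ be the projection. The curve $\{y=0\}$ lies in the smooth locus of $\tilde X$ with normal bundle $\mathcal O(-1)^2$. Let $X$ be obtained by contracting it to a node $o$.

**(2.5) Theorem.** *In both constructions, $X$ is a prime Fano 3-fold of genus 7 if and only if $C$ is a reduced curve with planar singularities. Every prime Fano 3-fold of genus 7 arises from exactly one of the two constructions. Up to isomorphism, $X$ and $C$ determine each other in case (S), and $X$ and $(C,f)$ determine each other in case (T).*

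*The singular points of $C$ and $\tilde X$ correspond bijectively. A singularity $\phi(z,w)=0$ of $C$ gives a singularity $\xi\eta=\phi(z,w)$ of $\tilde X$.*

Here $f$ is taken up to automorphisms of $\mathbb P^1$.

**(2.6) Theorem.** *A stable curve of genus 7 is a linear section of $\Sigma^-$ if and only if all cuts of its dual graph have size at least 3 and it is not a limit of smooth tetragonal curves.*

Theorem (2.5) is proved in Sections 3 and 4, Theorem (2.6) in Section 5, and (2.2) and (2.3) in Section 7.

## 3. Preliminaries

**(3.1)** Let $Y$ be the zero scheme of a section $s$ of a vector bundle $N$ on a smooth variety, with positive expected dimension. Let $\Theta(Y)$ be the projectivization of $\operatorname{coker}(ds)$. It is the scheme of pairs $(y,[\lambda])$ with $0\neq\lambda\in N_y^\vee$, $s(y)=0$ and $\lambda\circ ds=0$.

This scheme is finite exactly when $Y$ has the expected dimension and isolated hypersurface singularities. In that case it is the union of the spectra of the Tjurina algebras of $Y$. A variation $\dot s$ of $s$ deforms the singularities to first order by the restriction of $\lambda(\dot s)$ to $\Theta(Y)$.

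**(3.2)** We recall some facts on $\Sigma=\Sigma^\pm$ from [M]. It parametrizes one family of maximal isotropic subspaces of a quadratic space $U=\mathbb C^{10}$. Let $\mathcal U$ be the tautological subbundle.

- $\Sigma$ is arithmetically Gorenstein of degree 12, with $\omega_\Sigma=\mathcal O(-8)$ and $\det\mathcal U=\mathcal O(-2)$. The varieties $\Sigma^+$ and $\Sigma^-$ are projectively dual.
- The ideal $I$ of $\Sigma$ is generated by $I_2\cong U$, and its first syzygies are linear. The quadratic form of $U$ gives a relation $q\in\operatorname{Sym}^2I_2$ among the ten quadrics.
- The twisted normal bundle $N_\Sigma(-2)\subset I_2^\vee\otimes\mathcal O$ is $\mathcal U\subset U\otimes\mathcal O$.
- A smooth curve of genus 7 is a linear section of $\Sigma$ if and only if it has no $g^1_4$.

Linear sections are always understood to have the expected dimension.

**(3.2.1) Lemma.** *Let $Y$ be a reduced linear section of $\Sigma$ of positive dimension. In the span of $Y$, no cubic is singular along $Y$, and $q$ is the only quadratic relation among the quadrics containing $Y$, up to a scalar. The presentation of the projective variety $Y$ as a linear section is unique up to $\mathrm{Spin}(10)$.*

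*Proof.* By Bott's theorem no twist of $\mathcal U^\vee$ has intermediate cohomology. Hence $M=\bigoplus_kH^0(N_\Sigma^\vee(k))$ is Cohen–Macaulay of dimension 11. Its nonzero graded pieces, those with $k\geq2$, are irreducible representations, so $I\to M$ is onto. Let $J$ be the kernel. We have
$$\dim I_3=\dim M_3=144,\qquad \dim I_4=1104,\qquad \dim M_4=1050.$$
Thus $J_3=0$ and $J_4=\operatorname{Sym}^2U/\langle q\rangle$.

The linear forms defining $Y$ are a regular sequence on $M$ and on the coordinate ring of $\Sigma$. So $0\to J\to I\to M\to0$ stays exact modulo these forms. There $I$ becomes the ideal of $Y$, and $J$ becomes the ideal of forms singular along $Y$. This proves the first two assertions.

The embedding is recovered from $q$: it sends a smooth point of $Y$ to its normal space in $I_2(Y)^\vee$. ∎

**(3.2.2) Lemma.** *If $C$ in (S) is a reduced curve, every small deformation of $C$ is obtained by varying $W$.*

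*Proof.* For $0\le k\le9$ and $i>0$, Bott's theorem gives $H^i(T_\Sigma(-k))=0$, except that $H^9(T_\Sigma(-8))=\mathbb C$. The Koszul complex then gives $h^1(T_\Sigma|_C)\le9$. Since $N_{C/\Sigma}=\omega_C^{\oplus9}$, we have an exact sequence
$$H^0(N_{C/\Sigma})\to\operatorname{Ext}^1(\Omega_C,\mathcal O_C)\to H^1(T_\Sigma|_C)\to\mathbb C^9\to0.$$
So the first map is onto. Its source is the tangent space of the Grassmannian at $W$. ∎

**(3.3)** The following description of quadruple covers is that of [Sc] and [CE]. We need it for maps which may contract components.

Let $\mathcal E,\mathcal F$ be bundles on $\mathbb P^1$ of ranks 3 and 2, both of degree 10. Let $L$ be the tautological class of $\pi:P=\mathbb P(\mathcal E)\to\mathbb P^1$. Suppose that a section of $\pi^*\mathcal F^\vee(2L)$ vanishes on a reduced curve $C$, and let $f=\pi|_C$. We then say that $(C,f)$ *has bundles* $(\mathcal E,\mathcal F)$. Adjunction and the Koszul complex give
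$$\omega_{C/\mathbb P^1}=L|_C,\qquad R^1f_*\mathcal O_C=0,\qquad R\pi_*\mathcal I_C(2L)=\mathcal F,\qquad 0\to\mathcal E\to f_*\mathcal O_C(L)\to\mathcal O\to0 .$$

We denote a split bundle by its list of degrees. The divisor $\{\Psi_x=0\}\subset\mathbb P^3\times\mathbb P^1$ is $\mathbb P(\mathcal E)$ with $\mathcal E=(3,3,4)$ and $L=\mathcal O(1,3)$. Hence the reduced curves in (T) are exactly those with bundles $\mathcal E=(3,3,4)$ and $\mathcal F=(5,5)$. For them $\omega_C=\mathcal O(1,1)$ is very ample.

**(3.3.1) Lemma.** *Let $(C,f)$ have bundles $(\mathcal E,\mathcal F)$.*

(a) *Every small deformation of $(C,f)$ has bundles which are deformations of $(\mathcal E,\mathcal F)$.*

(b) *The map $\operatorname{Def}(C,f)\to\prod_{p\in\operatorname{Sing}C}\operatorname{Def}(C,p)$ is smooth.*

*Proof.* (a) The obstructions to deforming $P\supset C$ along with $(C,f)$ lie in $H^2(T_{P/\mathbb P^1}\otimes\mathcal I_C)$. This group vanishes by the Koszul complex, because $T_{\mathbb P^2}(-2)$ and $T_{\mathbb P^2}(-4)$ are acyclic. By base change, $\pi_*\mathcal I_C(2L)$ deforms and continues to generate the ideal.

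(b) The obstructions lie in $H^1$ of the cokernel of $T_C\to f^*T_{\mathbb P^1}$. This cokernel is supported in finitely many fibers, so its $H^1$ vanishes because $R^1f_*\mathcal O_C=0$. ∎

**(3.4) Proposition.** *In both (S) and (T), $C$ is a reduced curve with planar singularities if and only if $\tilde X$ is a 3-fold with isolated hypersurface singularities. When this holds:*

(a) *the singularities correspond as stated in (2.5);*

(b) *the variations of $W$, or of $\Psi$, induce a versal deformation of all singular points of $C$ simultaneously, and likewise for $\tilde X$;*

(c) *over the set of parameters with $C$ smooth, there is an isomorphism of local systems $\Phi:H_1(C,\mathbb Q)\to H_3(\tilde X,\mathbb Q)$, compatible with changes of coordinates;*

(d) *$X$ is a prime Fano 3-fold of genus 7.*

*Proof.* We claim that $\Theta(C)=\Theta(\tilde X)$ as schemes.

In case (S), the dual smooth varieties $\Sigma^\pm$ have the same conormal variety. Both schemes are its intersection with $\mathbb P(W^\perp)\times\mathbb P(W)$.

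In case (T), both are quotients of open parts of $\{d\Psi=0\}$ by the same torus $(\mathbb C^*)^3$. For $C$ the open part is $y,u,(x,t)\neq0$, and for $\tilde X$ it is $(x,y),t,u\ne0$. If $t=0$ or $y=0$, the equation $d_y\Psi=0$ reads $x(u_1l_1+u_2l_2)=0$, which forces $x=0$. So both open parts are given by $y,t,u\ne0$.

The first assertion now follows from (3.1). So does (a), since an isolated hypersurface singularity of given dimension is determined by its Tjurina algebra [MY].

For $C$, assertion (b) follows from (3.2.2) in case (S). In case (T) it follows from (3.3.1), as the bundles $(3,3,4)$ and $(5,5)$ are rigid. By (3.1), the Kodaira–Spencer maps for the singularities of $C$ and of $\tilde X$ agree up to sign. Indeed, in case (S) both restrict a bilinear form on $W^\perp\times W$ to $\Theta$, and in case (T) both restrict $\dot\Psi$ to $\Theta$. Hence (b) holds for $\tilde X$.

For (c) in case (S), we use Kuznetsov's theorem [Ku]. The rank 2 bundle $\operatorname{coker}(\mathcal U_-\to\mathcal U_+^\vee)$ on $X\times C$ embeds $D^b(C)$ in $D^b(X)$ as the orthogonal of two exceptional bundles. It therefore induces an isomorphism on odd rational cohomology. The bundle is defined equivariantly for all $W$ at once, which gives $\Phi$.

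In case (T) with $C$ smooth, the $2\times3$ matrix $(l_i,q_{i0},q_{i1})$ vanishes nowhere on $\mathbb P^3$, since $C$ contains no rational curve. So $C$ is isomorphic to the locus where it has rank one. The flop of $\tilde X$ along $\{y=0\}$ is defined by the same equations, with $y\ne0$ and $(x,t)\ne0$. It is the blow-up of $\mathbb P^3$ along $C$, and this gives $\Phi$.

Finally, the singularities in (a) are terminal. By adjunction $-K_{\tilde X}$ is the pull-back of an ample class of degree 12 on $X$. Smoothing isolated hypersurface singularities of a 3-fold does not change $b_2$. So $b_2(\tilde X)$ is 1 in case (S) and 2 in case (T), and (d) follows. ∎

## 4. Anti-canonical models

**(4.1)** In this section we finish the proof of (2.5). Let $X$ be a prime Fano 3-fold of genus 7. Its singularities are isolated hypersurface singularities. By [P, §4], $H=-K_X$ embeds $X$ in $\mathbb P^8$ as an intersection of quadrics.

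Let $Z\subset S\subset X$ be very general linear sections of dimensions 1 and 2. Then $S$ is a smooth K3 surface and $Z$ is a non-trigonal canonical curve. All three are arithmetically Gorenstein. Their ideals are generated by ten quadrics, and $I_2(X)\cong I_2(S)\cong I_2(Z)$. Since $K_X+H=0$, the Noether–Lefschetz theorem of [RS] gives $\operatorname{Cl}X\cong\operatorname{Pic}S$.

By Schreyer [Sc], there are three possibilities.

1. $Z$ has no $g^1_4$.
2. $Z$ has a unique $g^1_4$ and no $g^2_6$. The $g^1_4$ has bundles $(3,3,4)$, $(5,5)$.
3. $Z$ has a $g^2_6$. It is then a quadric section of a sextic surface $R_2\subset\mathbb P^6$, which is a possibly singular del Pezzo surface or an elliptic cone. The resolution of $R_2$ is self-dual, with Betti numbers $1,9,16,9,1$.

**(4.2) Exclusion of No. 3.** The resolution of $Z$ is that of $R_2$ tensored with the Koszul complex of a tenth quadric. Lift it to a resolution of $X$. Let $c$ be the row of coefficients of the tenth quadric in the 16 linear syzygies. Then $c=x'c'+x''c''$, where $x',x''$ are the equations of $\mathbb P^6$ and $c',c''$ are constant rows.

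Let $B$ be the $16\times9$ matrix of linear second syzygies. From $cB=0$ we get $c'B_0=c''B_0=0$, where $B_0$ is the corresponding matrix for $R_2$. By self-duality, the rows of $B_0$ are linearly independent over $\mathbb C$. Hence $c=0$.

So all syzygies of $R_2$ lift to the first nine quadrics. These define a 4-fold $R_4$ whose cone is a flat graded deformation of the cone over $R_2$, with base the $(x',x'')$-plane. The 3-fold $X$ is a quadric section of $R_4$, so $\dim\operatorname{Sing}R_4\le1$. The nine quadrics span the space involved in the linear syzygies of $X$, so $R_4$ does not depend on $Z$. Its general section $R_2$ is therefore the smooth sextic del Pezzo surface.

The semi-universal deformation of the cone over this surface has two components. Their total spaces are the cones over $(\mathbb P^1)^3$ and $\mathbb P^2\times\mathbb P^2$ [A]. By graded versality [Pi], the nine quadrics are pulled back from the equations of one of these Segre varieties by a linear map $\lambda$.

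At a point of $X\cap\mathbb P(\ker\lambda)$ all nine quadrics would be singular, and $X$ would have embedding dimension at least 7. So $\lambda$ is regular on $X$. We obtain a non-constant morphism from $X$ to $\mathbb P^1$ or $\mathbb P^2$, contradicting $\rho(X)=1$.

**(4.3) No. 1 gives (S).** We follow Mukai's method for curves. By (3.2), $Z$ is a linear section of $\Sigma^+$. Lift its relation $q$ to $\operatorname{Sym}^2I_2(X)$.

On $\mathbb P^7\supset S$, the quartic defined by $q$ vanishes on $\mathbb P^6$. It is thus a linear form times a cubic singular along $S$. By (3.2.1), any such cubic vanishes on $\mathbb P^6$. It is then zero, because no quadric is singular along $S$. So $q$ is a relation on $\mathbb P^7$, and by the same argument on $\mathbb P^8$.

Differentiating this relation twice shows that $N_X(-2)\subset I_2(X)^\vee\otimes\mathcal O$ is isotropic over the smooth locus. This defines a morphism $\psi:X_{\rm sm}\to\Sigma^+$ extending the embedding of $Z$. We have $\psi^*\mathcal O(2)=\det(N_X^\vee(2))=\mathcal O(2)$. As $\operatorname{Cl}X$ has no torsion, $\psi$ is induced by a linear map $\lambda:\mathbb C^9\to\mathbb S^+$.

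The space $\lambda^*I_2(\Sigma^+)\subset I_2(X)$ restricts onto $I_2(Z)$, so it equals $I_2(X)$. Since $X$ is not a cone, $\lambda$ is injective. Thus $X$ is a linear section of $\Sigma^+$.

**(4.4) No. 2 gives (T).** The curve $Z$ has Clifford index 2. By [GL] and [Kn, Lemma 8.3], $S$ contains a smooth curve $F$ with $(F^2,F\cdot H)=(0,4)$ or $(2,6)$. The second would give a $g^2_6$, so $F$ is an elliptic quartic. Denote also by $F$ the corresponding class in $\operatorname{Cl}X$.

An elliptic quartic is projectively normal, so $H^1(S,F-mH)=0$ for $m\ge1$. Also $H^1(S,-F-mH)=0$ for $m\ge0$. A reflexive sheaf on $X$ has no $H^1$ after a very negative twist. Descending induction on $m$ thus gives $H^1(X,F-H)=H^1(X,-F)=0$. Hence
$$H^0(X,F)=\langle t_0,t_1\rangle,\qquad H^0(X,H-F)=\langle y_1,\dots,y_4\rangle,$$
and these spaces restrict isomorphically to $S$ and to $Z$.

The six $2\times2$ minors of $(t_jy_i)$ define a 5-dimensional quartic scroll containing $X$. Its section by $\mathbb P^6$ is the smooth 3-dimensional scroll $Y$ of $Z$. So its vertex is a point or a line. Let $P\to\mathbb P^1$ be the $\mathbb P^4$-bundle resolving it. We have
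$$h^0(P,2H-F)=24,\qquad h^0(X,2H-F)\le4+h^0(S,2H-F)=22.$$
So two independent sections $G_1,G_2$ of $2H-F$ vanish on $X$.

They remain independent on $Y$. Indeed, a section vanishing on $Y$ has the form $x'a+x''b$ with $a,b\in\langle y_i\rangle$. If it also vanishes on $X$, restricting to $S=\{x'=0\}$ gives $b=0$, and then $a=0$. Hence $G_1,G_2$ restrict to the equations of $Z$ in $Y$. It follows that the six minors and the four products $t_jG_i$ form a basis of $I_2(X)$.

All ten quadrics contain the vertex, and the minors are singular there. So $X$ is singular along the vertex, which must be a point. Thus $P=\mathbb P[0,1^4]$ and $G_i=xl_i+t_0q_{i0}+t_1q_{i1}$. If $l_1,l_2$ were dependent, the embedding dimension at the vertex would be at least 6. So $X$ is as in (T).

**(4.5)** The two cases are disjoint, since $Z$ is tetragonal in (T) and not in (S).

In case (S), each of $X$ and $C$ determines $W$ up to $\mathrm{Spin}(10)$, by (3.2.1).

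In case (T), the unique $g^1_4$ on $Z$ determines the span of the six minors in $I_2(X)$. Hence $X$ determines $P$ and the pencil $\langle G_1,G_2\rangle$. So it determines $\Psi$ up to linear changes of $u,y,t$ and substitutions $x\mapsto ax+\sum b_{ij}t_jy_i$. Likewise $(C,f)$ determines its scroll $\{\Psi_x=0\}$ and its pencil of equations there, hence $\Psi$ up to the same changes. Together with (3.4), this proves (2.5). ∎

## 5. Sections of the spinor tenfold

**(5.1)** We prove (2.6), and then determine the dual graphs in case (S). Call a stable curve of genus 7 *spinor* if it is a linear section of $\Sigma^-$. Let $D\subset\overline{\mathcal M}_7$ be the closure of the tetragonal locus. Let $\mathcal M\subset\overline{\mathcal M}_7\setminus D$ be the open substack of curves with no cut of size at most 2.

Being spinor is an open condition by (3.2.2), so spinor curves lie outside $D$. They have very ample $\omega_C$, so they lie in $\mathcal M$.

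Every smooth curve in $\mathcal M$ is spinor. The only boundary divisor meeting $\mathcal M$ is $\Delta_0$. It contains spinor curves, namely the nodal members of a Lefschetz pencil on a smooth K3 section of $\Sigma^-$. Hence *the non-spinor curves have codimension at least two in $\mathcal M$.*

**(5.2) Proof of (2.6).** A curve $C$ in $\mathcal M$ is 3-connected. It is not a double cover of $\mathbb P^1$, since such curves lie in $D$. By [FT] its canonical ring is generated in degree one. An Artinian reduction $A$ is then Gorenstein with Hilbert function $(1,5,5,1)$. As in [HR], consider the Koszul complex
$$\wedge^4A_1\to\wedge^3A_1\otimes A_1\to\wedge^2A_1\otimes A_2\to A_1\otimes A_3.$$
Its ranks are $5,50,50,5$, the first map is injective, and the last is surjective. So the non-vanishing of the Koszul group $K_{3,1}(C,\omega_C)$ is locally expressed by the vanishing of one $45\times45$ determinant.

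This determinant is nonzero at spinor curves. By (5.1), it is nonzero everywhere on $\mathcal M$. Then $K_{4,1}=0$, and by duality $K_{1,2}=0$. So the ideal of every curve in $\mathcal M$ is generated by quadrics.

Let $B$ be a smooth affine chart of $\mathcal M$ on which the Hodge bundle is trivialized. The variety
$$Q=\{(b,\lambda)\in B\times\operatorname{Hom}(\mathbb C^7,\mathbb S^-)\mid\lambda^*I_2(\Sigma^-)=I_2(C_b)\}$$
is affine, being given by a closed condition and the non-vanishing of a determinant. For $(b,\lambda)\in Q$, the map $\lambda$ is injective because $C_b$ is not a cone, and it presents $C_b$ as a linear section. So $Q$ maps onto the spinor locus $B^\circ$.

By (3.2.1) and (3.2.2), $Q\to B^\circ$ is a principal bundle for the reductive group $\mathbb C^*\cdot\mathrm{Spin}(10)$. Therefore $B^\circ$ is affine. The complement of an affine open set has pure codimension one, so $B^\circ=B$ by (5.1). ∎

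**(5.3) Exclusion of the graphs not of type S.** Suppose that a spinor curve has a cut of size at most 4 with both sides of positive genus. We may assume both sides connected. To arrange this, take a component of positive genus of one side, take a component of positive genus of its complement, and cut off the latter.

By openness, a general union $C'\cup C''$ of two smooth curves of positive genus, meeting in $n=3$ or $4$ points, is then spinor.

If $n=3$, the nodes are collinear, since the sections of $\omega_C$ vanishing at them form the 5-dimensional space $H^0(\omega_{C'})\oplus H^0(\omega_{C''})$. This is impossible in an intersection of quadrics containing no line.

If $n=4$, both genera are at most 3. The nodes then form a fiber of a map of degree 4 on each component. This is an admissible cover, so the curve lies in $D$, a contradiction.

**(5.4) Construction from a graph of type S.** Let $C$ be a general curve with dual graph $\Gamma$ of type S. By (2.6), it suffices to show that $C\notin D$. Otherwise there is an admissible cover $\hat C\to B$ of degree 4, where $B$ is a tree of rational curves and $\hat C$ has stable model $C$ [HM].

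A node of $B$ divides $B$ into two halves, whose preimages meet in at most four points. Since $\Gamma$ is of type S, one of the two preimages has only connected components of genus 0. Direct the corresponding edge of the dual tree of $B$ away from such a half. The directed tree has a sink $B_0$.

Now $\hat C$ is divided into pieces of two kinds:

- the smooth curves $C_j$ lying over $B_0$;
- connected curves of genus 0, each meeting the $C_j$ in a single fiber.

Repeatedly discard any piece of genus 0 which meets the others in only one point. Suppose that there remain $c$ curves $C_j$, with total genus $G$, and $t$ pieces of the second kind. Let $n_j$ be the number of attaching points on $C_j$, and $n=\sum n_j$. Since the genus is 7,
$$G-c+n-t=6.$$

The covers $C_j\to B_0$ have at most $2G-2c+8$ branch points in all. These and $t$ further points of $B_0$ determine the pointed curves $C_j$ up to finitely many choices. So these pointed curves depend on at most
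$$2G-2c+8+t-3=3G-3c+n-1$$
parameters. This number is not negative: for $t\ge3$ use $c\le4$, and for $t\le2$ use $G-c\ge6-3t$.

On the other hand, each stable pointed curve $C_j$ is a component of $C$ marked with all its nodes. As $C$ is general, at least $\sum(3g(C_j)-3+n_j)=3G-3c+n$ parameters are required. This is a contradiction.

Thus *a graph without loops is the dual graph of a spinor curve if and only if it is of type S.* The spinor curves with a given labelled graph form an irreducible family, being open in a product of moduli spaces of pointed curves.

## 6. Del Pezzo fibrations of degree 4

**(6.1)** In case (T), $\tilde X\to\mathbb P^1_t$ is a del Pezzo fibration of degree 4. Suppose that $C$ is nodal with smooth components $C_v$. Let $\Gamma$ be its dual graph, and put $d_v=\deg(f|_{C_v})$. We show that the pairs $(\Gamma,d)$ which occur are those of type T.

**(6.2) Exclusion of the pairs not of type T.** All cuts have size at least 3, since $\omega_C$ is very ample. Contracted connected subcurves have genus 0, since $R^1f_*\mathcal O_C=0$, and they meet each $C_w$ in one fiber. This gives (T2).

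Suppose that a cut of size $n\le4$ violates (T1). Both sides are connected, since each component of a side needs three edges. By (3.3.1) we may smooth the nodes inside the two sides and stay in (T). Then $C=C'\cup C''$ is a union of smooth double covers of $\mathbb P^1$, with genera satisfying $g'+g''=8-n\ge4$.

The sections of $\omega_{C/\mathbb P^1}$ vanishing on $C''$ form $\omega_{C'/\mathbb P^1}$, whose direct image contains $\mathcal O(g'+1)$. By (3.3), this gives a map $\mathcal O(g'+1)\to\mathcal E$, that is, a relative linear form vanishing on $C''$. Multiplying by the analogous form vanishing on $C'$ gives a nonzero map $\mathcal O(g'+g''+2)\to\mathcal F$. This contradicts $\mathcal F=(5,5)$.

**(6.3)** For the construction we begin with four *sheets* $p_i\times\mathbb P^1\subset\mathbb P^2\times\mathbb P^1$. In coordinates $(\alpha,\beta,\gamma)$, take
$$p_1=(1,0,0),\quad p_2=(-1,1,0),\quad p_3=(0,-1,1),\quad p_4=(0,0,1).$$
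The sheets are cut out by the pencil $\Pi=\langle\alpha\gamma,\ (\alpha+\beta+\gamma)\beta\rangle$. Its three singular members correspond to the three pairings of the sheets; $\alpha\gamma$ corresponds to $12|34$.

Over a point of $\mathbb P^1$ with local parameter $\tau$, we can modify the $\mathbb P^2$-bundle and the equations in three ways. In the last row, $q,q'$ is any basis of $\Pi$.

| | Coordinates divided by $\tau$ | New equations | New feature at $\tau=0$ |
|---|---|---|---|
| (i) | $\alpha$ | $\alpha\gamma=(\tau\alpha+\beta+\gamma)\beta=0$ | sheets 1, 2 cross |
| (ii) | $\alpha,\beta$ | $\alpha\gamma=(\tau\alpha+\tau\beta+\gamma)\beta=0$ | a line joins sheets 1, 2, 3 |
| (iii) | $\alpha,\beta,\gamma$ | $q=\tau q'=0$ | the conic $q$ joins all four sheets |

In each case the curve is nodal. By symmetry, (i) and (ii) can be applied to any two or three sheets. The *direction* of (i) is the singular conic pairing its two sheets, and the direction of (iii) is $q$.

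Perform such modifications over distinct points. Let $a$ be the number of kinds (ii) and (iii), and $m$ the number of kinds (i) and (iii). The bundle $\mathcal F$ of equations is obtained from $\Pi\otimes\mathcal O(a)$ by allowing $m$ simple poles, in the directions just defined. Both $\mathcal E$ and $\mathcal F$ have degree $2a+m$, and the curve has arithmetic genus $2a+m-3$.

**(6.4) Construction from a pair of type T.** Give $d_v$ sheets to each vertex $v$, and make the following modifications.

- If $d_v\geq2$, create $g_v+d_v-1$ *auxiliary* nodes between the sheets of $v$. Let $d_v-1$ of them join one sheet to all the others, and call these *protected*.
- For each edge between two vertices of positive degree, create a node between a sheet of one and a sheet of the other.
- A tree of the forest in (T2) has three or four outgoing edges. It is a trivalent vertex, a four-valent vertex, or two trivalent vertices. Realize it by (ii), by (iii) with a general conic, or by (iii) with a singular conic, respectively. Condition (T2) lets us attach its edges to distinct sheets.

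Smoothing the auxiliary nodes will give a curve with graph $(\Gamma,d)$. In particular $2a+m=10$, and $m$ is even.

We claim that the choices can be made so that no direction occurs more than $m/2$ times. Suppose that $q$ occurs $m_q>m/2$ times. Then $m_q\ge2$, so $q$ is singular, say $q=12|34$.

Suppose first that no vertex has sheets in both $\{1,2\}$ and $\{3,4\}$. Separate the vertices of positive degree accordingly, and place the remaining vertices so as to cut as few edges as possible. A modification of kind (i) then contributes one edge if its direction is not $q$, and none otherwise. One of kind (ii) contributes one edge. One of kind (iii) contributes one edge if its direction is $q$, and two otherwise. The cut has size
$$a+m-m_q<a+m/2=5,$$
contrary to (T1).

So some vertex has sheets on both sides, say 2 and 3. At most one protected node has direction $q$. Choose an unprotected modification of direction $q$, and exchange sheets 2 and 3 in it. This does not change $(\Gamma,d)$. It lowers $m_q$ by one and raises another count, which stays at most $m/2$. Repeating this proves the claim.

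For general positions $\tau_1,\dots,\tau_m$ of the poles we now have $\mathcal F=(5,5)$. Indeed, let $q_j$ be the directions. The assertion is that no nonzero $\sigma\in\Pi^\vee\otimes H^0(\mathcal O(m/2-1))$ satisfies the $m$ conditions $\sigma(\tau_j)(q_j)=0$. This is an open condition on the $\tau_j$. By the claim, the indices can be paired so that the two directions in each pair differ. The condition holds when the two points of each pair coincide and different pairs stay apart.

Smooth the auxiliary nodes, keeping the others, by (3.3.1). We get a stable curve $C$ with graph $(\Gamma,d)$ and with $\mathcal F=(5,5)$.

If $\mathcal E$ had a summand of degree $k\le2$, both equations would vanish on the corresponding section of $\mathbb P(\mathcal E)$, because $2k<5$. This section would be a component of $C$ on which $\omega_C$ has degree $k-2\le0$, contradicting stability. Hence $\mathcal E=(3,3,4)$, and $(C,f)$ is as in (T).

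**(6.5)** The pairs $(C,f)$ with a given labelled graph $(\Gamma,d)$ form an irreducible family. Such a pair consists of:

- the covers $C_v\to\mathbb P^1$ with $d_v>0$;
- the contracted pointed trees;
- for each tree, and each edge between vertices of positive degree, a choice of distinct attaching points in one fiber.

After a small perturbation, the covers are simply branched, and all branch points and attaching fibers are distinct. The covers then vary in an irreducible family by Clebsch's theorem. Their joint monodromy group is $\prod\mathfrak S_{d_v}$, which is transitive on the choices of attaching points in each fiber. This proves irreducibility. The pairs as in (T) form an open subset, by (3.3.1).

## 7. Small resolutions

**(7.1)** Let $V$ be a prime weak Fano 3-fold of genus 7, with anti-canonical model $X$. A small resolution of a terminal Gorenstein point has a small deformation whose exceptional curves are disjoint $(-1,-1)$-curves [Fr]. This blows down to a deformation of the point.

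By (3.4)(b), the deformations so chosen at the singular points of $\tilde X$ are induced by one variation of $W$ or $\Psi$. In case (T) we keep the node $o$ and its resolution. Gluing the resolutions gives a deformation of $V$, which is projective because $H^2(\mathcal O_V)=0$. Thus every deformation type has a member with $X$ nodal.

**(7.2)** Suppose that $X$ is nodal. Then $C$ is a stable curve, and the nodes of $\tilde X$ are indexed by the set $E$ of edges of its dual graph $\Gamma$.

Let $C_b$ and $\tilde X_b$ be nearby smooth members. For $\epsilon\in E$, let $\delta_\epsilon\in H_1(C_b)$ and $\sigma_\epsilon\in H_3(\tilde X_b)$ be the vanishing cycles. We have $\delta_\epsilon\ne0$, since no edge disconnects $\Gamma$. By (3.4), the two families have the same discriminant, with one smooth branch for each $\epsilon$. As $\Phi$ commutes with monodromy, the Picard–Lefschetz formula gives
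$$\Phi(\mathbb Q\delta_\epsilon)=\mathbb Q\sigma_\epsilon .$$

An orientation of the edge $\epsilon$ fixes the sign of $\delta_\epsilon$. A small resolution of the node fixes the sign of $\sigma_\epsilon$, and the other resolution gives the opposite sign. With these signs, an analytic small resolution $V\to\tilde X$ with exceptional curves $s_\epsilon$ has the exact sequence of Clemens [Cl]:
$$0\to H^2(\tilde X,\mathbb Q)\to H^2(V,\mathbb Q)\to\mathbb Q^E\to H_3(\tilde X_b,\mathbb Q).$$
The middle map is $A\mapsto(A\cdot s_\epsilon)$, and the last is $\epsilon\mapsto\sigma_\epsilon$. Match orientations with resolutions by requiring $\Phi(\delta_\epsilon)$ to be a positive multiple of $\sigma_\epsilon$. This matching respects isomorphisms, and it is locally constant in equisingular families.

As $H^2(\mathcal O_V)=0$, the 3-fold $V$ is projective exactly when some class $A$ is positive on every $s_\epsilon$. This means that the $\sigma_\epsilon$, or equivalently the $\delta_\epsilon$, satisfy a relation with all coefficients positive. The relations among the $\delta_\epsilon$ are the coboundaries of functions on the vertices of $\Gamma$. Hence *$V$ is projective if and only if the orientation is acyclic.* In particular, $\Gamma$ must have no loops.

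The relations form a space of dimension #vertices $-\,1$, and the $\sigma_\epsilon$ span a space of dimension $b_1(\Gamma)$. So
$$\rho(V)=\rho(\tilde X)+\#\text{vertices}-1,\qquad h^{1,2}(V)=7-b_1(\Gamma)=\sum g_v.$$

In case (T) there are also two resolutions of the node $o$. We label them by a sign, with $+$ for the one given by $\tilde X$. The class $F$ is Cartier on $X\setminus\{o\}$ and has degree $\pm1$ on the curve over $o$. Adding a multiple of $F$ to $A$ shows that the sign does not affect projectivity.

**(7.3) Proof of (2.2).** By (2.5), Sections 5 and 6, and (7.2), every $V$ with nodal anti-canonical model has well-defined data as in (2.2), and all such data occur. The 3-folds with given data form a connected family, by (5.4) and (6.5). The flops of $V$ are the other projective small resolutions of $X$. In view of (7.1), it remains to show that different data give different deformation types.

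Weak Fano manifolds have unobstructed deformations [Sa], so each connected component of their moduli stack is irreducible. In such a component, the members whose $K$-trivial curves are disjoint $(-1,-1)$-curves form a Zariski open subset, which is therefore connected. These curves persist under deformation. So over this subset the anti-canonical models form an equisingular family, and $\rho(X)$ is constant.

Case (S) persists under small deformations, because having non-tetragonal curve sections is an open condition. Case (T) persists, because the class $F\in\operatorname{Pic}V$ extends. The vector spaces used in (4.3) and (4.4) have constant dimension, so $W$ or $\Psi$ can locally be chosen to vary continuously. Hence the data are locally constant, and so constant. ∎

**(7.4) Proof of (2.3).** The table in (2.3.1) is immediate from the definitions. The two families of [T] are identified by their values $e=1$ and $e=3$.

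A stable graph of genus 7 has at most 12 vertices. In type T, a tree with $k\le2$ vertices contributes at least $k+1$ to the sum $2a+m=10$ in (6.4). So a graph of type T has at most $4+6$ vertices. Thus $\rho\le12$.

Now take a cycle with vertex set $\mathbb Z/9$. Add three vertices, each joined to the three vertices of one residue class modulo 3, and give all vertices weight 0. This trivalent graph has genus 7, twelve vertices, and no cycle shorter than 5.

A side with $s\le4$ vertices is a forest and gives a cut of size at least $s+2$. A side with $s=5$ or $6$ vertices spans at most $s$ edges and gives a cut of size at least $s$. So the graph is of type S. Contracting all edges between two adjacent vertices, with the weight that keeps the genus 7, preserves type S. Hence every value $1\le\rho\le12$ occurs.

This graph has at least $(2^9-2)\cdot4^3=32640$ acyclic orientations. The added vertices lie on three pentagons each and the others on four. So every automorphism preserves the 9-cycle, and there are at most 18 automorphisms. The graph therefore gives more than 1800 types. ∎

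## References

[A] K. Altmann, The versal deformation of an isolated toric Gorenstein singularity, Invent. Math. 128 (1997).

[BKM] A. Bayer, A. Kuznetsov, E. Macrì, Mukai models of Fano varieties, arXiv:2501.16157.

[CE] G. Casnati, T. Ekedahl, Covers of algebraic varieties I, J. Algebraic Geom. 5 (1996).

[Cl] C. H. Clemens, Double solids, Adv. Math. 47 (1983).

[CHNP] A. Corti, M. Haskins, J. Nordström, T. Pacini, Asymptotically cylindrical Calabi–Yau 3-folds from weak Fano 3-folds, Geom. Topol. 17 (2013).

[CM] J. Cutrone, N. Marshburn, Towards the classification of weak Fano threefolds with $\rho=2$, Cent. Eur. J. Math. 11 (2013).

[FT] M. Franciosi, E. Tenni, The canonical ring of a 3-connected curve, Rend. Lincei Mat. Appl. 25 (2014).

[Fr] R. Friedman, Simultaneous resolution of threefold double points, Math. Ann. 274 (1986).

[Fj] K. Fujita, Elementary links from prime Fano threefolds along two lines, arXiv:2604.08097.

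[Fk] T. Fukuoka, On the existence of almost Fano threefolds with del Pezzo fibrations, Math. Nachr. 290 (2017).

[GL] M. Green, R. Lazarsfeld, Special divisors on curves on a K3 surface, Invent. Math. 89 (1987).

[HM] J. Harris, D. Mumford, On the Kodaira dimension of the moduli space of curves, Invent. Math. 67 (1982).

[HR] A. Hirschowitz, S. Ramanan, New evidence for Green's conjecture on syzygies of canonical curves, Ann. Sci. École Norm. Sup. 31 (1998).

[IM] A. Iliev, D. Markushevich, Elliptic curves and rank-2 vector bundles on the prime Fano threefold of genus 7, Adv. Geom. 4 (2004).

[JPR] P. Jahnke, T. Peternell, I. Radloff, Threefolds with big and nef anticanonical bundles II, Cent. Eur. J. Math. 9 (2011).

[Kn] A. L. Knutsen, On $k$th-order embeddings of K3 surfaces and Enriques surfaces, Manuscripta Math. 104 (2001).

[Ku] A. Kuznetsov, Derived category of $V_{12}$ Fano threefolds, arXiv:math/0310008.

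[KP1] A. Kuznetsov, Yu. Prokhorov, On higher-dimensional del Pezzo varieties, Izv. Math. 87 (2023).

[KP2] A. Kuznetsov, Yu. Prokhorov, One-nodal Fano threefolds with Picard number one, arXiv:2312.13782.

[MY] J. Mather, S. S.-T. Yau, Classification of isolated hypersurface singularities by their moduli algebras, Invent. Math. 69 (1982).

[M] S. Mukai, Curves and symmetric spaces I, Amer. J. Math. 117 (1995).

[Pi] H. Pinkham, Deformations of algebraic varieties with $G_m$ action, Astérisque 20 (1974).

[P] Yu. Prokhorov, Rationality of Fano threefolds with terminal Gorenstein singularities I, arXiv:1907.05678.

[RS] G. V. Ravindra, V. Srinivas, The Noether–Lefschetz theorem for the divisor class group, J. Algebra 322 (2009).

[Sa] T. Sano, Unobstructedness of deformations of weak Fano manifolds, Int. Math. Res. Not. (2014).

[Sc] F.-O. Schreyer, Syzygies of canonical curves and special linear series, Math. Ann. 275 (1986).

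[Sw] D. Swinarski, Some singular curves in Mukai's model of $\overline M_7$, arXiv:2304.12936.

[T] K. Takeuchi, Weak Fano threefolds with del Pezzo fibration, Eur. J. Math. 8 (2022). Numbering follows the 2009 arXiv version.
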